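\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newcommand{\mi}{\widetilde M}
\newcommand{\oo}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ff}{\mathcal F}

\begin{document}

\title{QUASIGEODESIC PSEUDO-ANOSOV FLOWS\\ in ARBITRARY CLOSED 3-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract} $-$
We prove that a pseudo-Anosov flow in a closed three manifold is quasigeodesic if and only if every free homotopy class of closed orbits is finite. The manifold may be toroidal, and the flow may be singular or non transitive. In a graph manifold the condition says, after passing to a finite cover, that no two free Seifert pieces are adjacent. The proof associates an invariant measure to a sequence of inefficient orbit segments. Using the ideal circle of the orbit space we show that this measure lives on finitely many closed orbits, each homotopic into a torus of the JSJ decomposition. We then show that spiraling around these orbits cannot produce shortcuts.}

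\section{Introduction}

Let $\Phi$ be a flow in a closed $3$-manifold $M$, and let $\phi_t$ be its lift to the universal cover $\mi$. The flow is {\em quasigeodesic} if every orbit of $\phi_t$ is a quasi-isometrically embedded line. It is {\em uniformly quasigeodesic} if there is a constant $C$ with
$$T\ \le\ C\,\bigl(d(z,\phi_Tz)+1\bigr)\qquad\text{for all } z\in\mi,\ T\ge0 .$$
We determine which pseudo-Anosov flows have these properties. Anosov flows are included throughout.

Most earlier work concerns hyperbolic manifolds. Suspensions are quasigeodesic \cite{CT,Ze}, and so are pseudo-Anosov flows almost transverse to finite depth foliations \cite{FM}. Fenley found Anosov flows that are not \cite{Fe1}. He later proved that a pseudo-Anosov flow in a hyperbolic manifold is quasigeodesic exactly when its free homotopy classes have uniformly bounded size \cite{Fe4}, and that for Anosov flows the only exceptions are the $\mathbb R$-covered ones \cite{Fe5}. The criterion of \cite{Fe4} is obtained by recovering the sphere at infinity from the flow, so it is tied to Gromov hyperbolic groups.

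Toroidal manifolds carry a great variety of pseudo-Anosov flows, and there only special cases were known. Barthelm\'e and Fenley showed that an $\mathbb R$-covered Anosov flow is not quasigeodesic if the manifold has an atoroidal piece \cite{BF}. Chanda and Fenley showed that the Franks--Williams flows are quasigeodesic \cite{CF}. Two difficulties arise in general. Being quasigeodesic is no longer a local property, and there are quasigeodesic flows with infinite chains of perfect fits, the feature that \cite{Fe4} has to exclude.

\begin{define}
The {\em free homotopy class} of a closed orbit $\gamma$ is the set of closed orbits having a nonzero multiple freely homotopic to a multiple of $\gamma$. Negative multiples are allowed.
\end{define}

\noindent{\bf Main theorem} $-$ {\em For a pseudo-Anosov flow $\Phi$ in a closed $3$-manifold the following are equivalent:
\begin{enumerate}
\item $\Phi$ is quasigeodesic;
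\item $\Phi$ is uniformly quasigeodesic;
\item every free homotopy class of closed orbits of $\Phi$ is finite.
\end{enumerate}}

No uniform bound is assumed in (3). For hyperbolic manifolds the theorem contains the hard direction of Fenley's criterion. Together with the easy direction, it shows that an unbounded flow in such a manifold has an infinite free homotopy class. This was asked at the end of \cite{Fe4}.

The condition can be checked piece by piece. Following Barbot and Fenley \cite{BaF1,BaF2}, a Seifert piece of the JSJ decomposition is {\em periodic} if a power of its fiber is represented by a closed orbit, possibly traversed several times, and {\em free} otherwise. Every manifold that carries a pseudo-Anosov flow and is not geometric has a finite cover as in the next statement.

\medskip\noindent{\bf Theorem A} $-$ {\em Suppose that $M$ is orientable, has a non trivial JSJ decomposition, and that each Seifert piece is the product of a circle and a hyperbolic surface. Then a pseudo-Anosov flow in $M$ is quasigeodesic if and only if
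\begin{enumerate}
\item[(i)] no JSJ torus has free Seifert pieces on both sides, and
\item[(ii)] no infinite free homotopy class is represented by an element of the fundamental group of a hyperbolic piece.
\end{enumerate}}

For graph manifolds only (i) remains. In particular, totally periodic flows, those in which all pieces are periodic Seifert pieces, are quasigeodesic.

Barthelm\'e and Fenley classified the $\mathbb R$-covered Anosov flows whose classes are all finite \cite{BF}. With the Main theorem this shows that an $\mathbb R$-covered Anosov flow is quasigeodesic only if it is a suspension or, up to finite covers, a geodesic flow. The conjecture in the preprint version of \cite{BF}, that all $\mathbb R$-covered flows in graph manifolds are quasigeodesic, is therefore false. This uses only the easy implication (1)$\Rightarrow$(3).

\bigskip\noindent\underline{Strategy of proof of the Main theorem}

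\smallskip
The substantial implication is (3)$\Rightarrow$(2). Call a point of $M$ {\em efficient} if the time that any orbit segment spends near it is bounded by a linear function of the distance between the endpoints of the segment in $\mi$. If (2) fails, there are segments whose endpoints are at distance sublinear in their length. They equidistribute to an invariant measure whose support contains no efficient point. So we need not understand all orbits, only the recurrent ones. There are three steps.

First we give two sources of efficient points, valid for any pseudo-Anosov flow (Section 4). A point is efficient if its stable and unstable leaves generate finite and distinct families under perfect fits. It is also efficient if its orbit crosses an immersed Birkhoff torus.

Next we show that under (3) every recurrent point which is not periodic is efficient (Sections 3 and 5). If the first source does not apply, the point starts an infinite string of lozenges. A return of the orbit then fixes the end of this string, and this produces a Birkhoff torus.

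It remains to consider segments which spend almost all of their time spiraling around finitely many closed orbits parallel to JSJ tori (Section 6). The spirals could only cancel if some torus carried three distinguished directions. We show that this would create an infinite free homotopy class.

Several ideas come from earlier work. Lemma \ref{attract} is a partial version of the convergence property of \cite{Fe3,Fe4}, and turning perfect fits into lozenges by recurrence also goes back to \cite{Fe4}. Counting nested annuli is taken from Bowditch \cite{Bow}. Limits of long strings of lozenges, and the alternative between crossing and non crossing strings, appear in \cite{Fe5}. Lemma \ref{nocancel} uses an abelian variant of Osin's lemma on isolated components \cite{Os}. For Anosov flows, the fact that infinite classes avoid periodic pieces is in \cite{BF}. Unlike \cite{Fe4}, we use geometrization.

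\section{Background: Pseudo-Anosov flows}

We use topological pseudo-Anosov flows as in \cite{Fe4,BM}. Orbits are $C^1$ with continuous nonzero tangent field, so time and length are comparable. Put $G=\pi_1(M)$.

The conditions in the Main theorem are invariant under finite covers and orbit equivalence. If $G$ is virtually solvable then $\Phi$ is an Anosov suspension, and if $M$ is Seifert fibered then $\Phi$ is a geodesic flow up to finite covers \cite{BaF1}. In these cases all three conditions hold. So we make the following assumption, which can be arranged in a finite cover \cite{AFW}.

\medskip\noindent{\bf Standing assumption} $-$ $M$ is orientable, and is either hyperbolic or as in Theorem A. In the second case, if a JSJ torus has Seifert pieces on both sides then their fibers are independent in the torus, and every $\ZZ^2<G$ is virtually conjugate into a piece.

\medskip
The orbit space $\oo$ of $\phi_t$ is a plane, and $\Theta:\mi\to\oo$ is a trivial line bundle \cite{FM}. The group $G$ acts on $\oo$ preserving orientation and two singular foliations, with leaves $W^s(p)$ and $W^u(p)$. A stable and an unstable leaf meet at most once. The leaves through $p$ cut a neighborhood of $p$ into {\em quadrants}. When they contain no singular point other than possibly $p$, we regard the quadrants as components of $\oo-(W^s(p)\cup W^u(p))$, each with one stable and one unstable {\em side}.

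A {\em rectangle} is a compact disk foliated as a product. We draw stable leaves horizontally. A stable and an unstable ray make a {\em perfect fit} if they have subrays forming the noncompact sides of a properly embedded rectangle with one corner removed. A ray makes at most one perfect fit on each side. A {\em lozenge} is the interior of a properly embedded rectangle with two opposite corners removed. The two remaining points are its {\em corners}. A quadrant at $p$ contains at most one lozenge with corner $p$. That lozenge consists of the intersections of the leaves crossing the two sides of the quadrant.

We use the following known facts. The book \cite{BM} is a general reference.

\medskip\noindent{\bf (P1) Periodic points} \cite{Fe2}. A point or leaf is {\em periodic} if its stabilizer is non trivial. The stabilizer is then cyclic, and a periodic leaf contains exactly one periodic point. Singular leaves and non separated leaves are periodic, and there are finitely many up to $G$. A leaf making a perfect fit with a periodic leaf is periodic.

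For periodic $p$, let $g_p$ generate the subgroup preserving every quadrant at $p$. It contracts one leaf through $p$ and expands the other. The points whose stabilizers meet $\langle g_p\rangle$ non trivially are the vertices of a locally finite tree, the {\em tree of $p$}. Its edges are the lozenges with a corner at such a point, and they are pairwise disjoint. We have $g_q=g_p^{\pm1}$ for every vertex $q$, so leaves through distinct vertices are disjoint. Every perfect fit made by a leaf through a vertex belongs to an edge at that vertex. The free homotopy class of $p$ is the image in $M$ of the vertex set.

\medskip\noindent{\bf (P2) Contraction and closing.} Let $K$ be a rectangle, and let $z_n\in\mi$ be a bounded sequence over $K$. Suppose that $t_n\to+\infty$, $h_n\in G$ and $h_n\phi_{t_n}z_n\to w$. If $J_n$ is the stable segment of $K$ through $\Theta(z_n)$, then $h_nJ_n\to\Theta(w)$. The same holds for unstable segments when $t_n\to-\infty$.

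Suppose also that $z_n=z$ is constant, that $t_n\to+\infty$, that $\Theta(z)$ and $\Theta(w)$ are interior to $K$, and that $h_n$ preserves the orientations of both foliations of $K$. Then for large $n$ the element $h_n$ fixes a point $r_n$ and its quadrants, and $r_n\to W^s(\Theta z)\cap W^u(\Theta w)$.

\medskip\noindent{\bf (P3) Forbidden regions.} There is no product region \cite{Fe2}. That is, there is no interval of parallel rays such that every transverse leaf meeting one of them meets all of them. There is no $(3,1)$ ideal quadrilateral, that is, no properly embedded rectangle with three corners removed \cite[Section 4]{Fe4}.

\medskip\noindent{\bf (P4) The ideal circle} \cite{Fe3,BFM}. A circle $S$ compactifies $\oo$ to a closed disk, and the action of $G$ extends. Every ray of a leaf has an ideal point in $S$. Two rays have the same ideal point exactly when they are joined by a finite chain of perfect fits. Distinct rays from a point have distinct ideal points. Every arc of $S$ contains ideal points of uncountably many leaves.

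Let $\ell_n$ be nonsingular leaves of one foliation whose closures converge in the Hausdorff topology to a set $L$. Then $L$ is either one ideal point, or the closure of a finite or infinite sequence of lines in pairwise non separated leaves, consecutive lines sharing an ideal point. An infinite sequence lies in one side of a {\em scalloped region}. This is an open set foliated as a product and bounded by four bi-infinite sequences of non separated leaves. These accumulate at four {\em corners} in $S$, which are not ideal points of leaves. The stabilizer of a scalloped region is virtually abelian.

\medskip\noindent{\bf (P5) Fixed points at infinity} \cite{BFM,BM}. The fixed set in $S$ of a nonzero power of $g_p$ is the closure of the set of ideal points of leaves through vertices of the tree of $p$. If no nonzero power of $g$ has a fixed point in $\oo$, then $g$ has either at most two fixed points in $S$, or exactly four, which are the corners of a scalloped region.

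\medskip\noindent{\bf (P6) Tori} \cite{Ba,BaF1}. Let $A\cong\ZZ^2$ be a subgroup of $G$. The non trivial elements of $A$ with a fixed point in $\oo$ span one or two lines in $A\otimes\mathbb R$, the {\em periodic directions}. If there are two, a finite index subgroup of $A$ fixes the corners of a scalloped region. The tree of any periodic direction contains an axis for $A$. We call this axis a {\em toral chain} of $A$.

If $g\neq1$ preserves a lozenge and its corners, there is a $g$-invariant strip in $\mi$, with compact quotient, bounded by the two corner orbits. Its interior is transverse to the flow and projects homeomorphically to the lozenge.

\medskip\noindent{\bf (P7) Basic sets} \cite{Mo,BBM}. The closed orbits are contained in finitely many compact invariant sets, each having a dense orbit. There are finitely many closed orbits of period below any given bound.

\begin{lemma}\label{ztwo}
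Suppose that $p$ has a finite free homotopy class and that its tree contains a ray. Then some $h\in G$ preserves the tree and takes a directed edge of the ray to a later one, and $\langle g_p,h^2\rangle\cong\ZZ^2$.

Consequently, if $g\in G$ has infinitely many fixed points in $S$ and no nonzero power of $g$ lies in a $\ZZ^2$ subgroup, then a power of $g$ fixes a periodic point with infinite class.
\end{lemma}

\begin{proof}
The directed edges of the ray lie in finitely many $G$-orbits, which gives $h$. It takes a vertex to a vertex, so it normalizes $\langle g_p\rangle$ and preserves the tree. It acts on the tree as a translation, so $\langle g_p,h^2\rangle\cong\ZZ^2$. For the last claim, (P5) shows that a power of $g$ fixes a point whose tree is infinite.
\end{proof}

\section{Properties of perfect fits and limits of strings}

A {\em chain} is a finite or infinite sequence of lozenges $C_0,C_1,\dots$, where $C_k$ has corners $p_k,p_{k+1}$ and $C_{k+1}\ne C_k$. Chains $(C_k)$ and $(C_k')$ are {\em interlaced} if $p_0'\in C_0$ and $p_1\in C_0'$.

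A point is {\em obstructed} if it is singular or is a corner of two lozenges in adjacent quadrants. Two such lozenges have sides in two non separated leaves, which make perfect fits with a leaf through the point. So by (P1) an obstructed point lies on a periodic leaf, and there are finitely many obstructed periodic points up to $G$.

\begin{lemma}\label{inter}
Let $r$ be a point of a lozenge $C$. Every lozenge with corner $r$ contains a corner of $C$, and so $r$ is not obstructed. For interlaced chains, the relations
$$p_0'\in C_0,\quad p_1\in C_0',\quad p_1'\in C_1,\quad p_2\in C_1',\quad\dots$$
hold up to the first lozenge in this list which does not exist.
\end{lemma}

\begin{proof}
The point $r$ is nonsingular, and its four rays cross the four sides of $C$. If a quadrant at $r$ contains a lozenge, then the two sides of $C$ crossing the sides of this quadrant meet in that lozenge. They do not meet when they make a perfect fit. This proves the first statement.

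For the second, $p_1\in C_0'$ and $C_0$ contains the corner $p_0'$ of $C_0'$. So the other lozenge $C_1$ at $p_1$ contains $p_1'$. Now repeat with the roles of the chains exchanged.
\end{proof}

A {\em flag} is a pair $y=(p,Q)$ consisting of a nonsingular point of $\oo$ and a quadrant at it. The analogous pairs in $M$ form a fourfold cover $\widehat M$ of the complement of the singular orbits, and the flow lifts to $\widehat M$. Flags in the interior of a rectangle are {\em parallel} if their quadrants point in the same direction. Two parallel flags are {\em linked} if the base point of one lies in the open quadrant of the other. Being linked is an open condition.

A {\em string} is a chain in which consecutive lozenges lie in opposite quadrants, and the leaves through every $p_k$, except possibly a last one, are nonsingular. The flag $y=(p,Q)$ {\em starts} the string if $p_0=p$ and $C_0\subset Q$. We then write $C(y)=C_0$. Strings started by linked flags are interlaced.

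\begin{lemma}\label{ends}
Let $y$ start an infinite string, and let $Q_k$ be the quadrant at $p_k$ containing $C_k$. The closures of the $Q_k$ decrease to a single point $\xi(y)\in S$, the {\em end} of the string. It is not an ideal point of a leaf, and ideal points of the leaves through the $p_k$ accumulate on it from both sides.

Interlaced infinite strings have the same end. So do infinite strings started by parallel flags on a common leaf segment of a rectangle.
\end{lemma}

\begin{proof}
Each leaf through $p_{k+1}$ lies in $Q_k$, and bounds a half plane in $Q_k$ containing $Q_{k+1}$. Hence every leaf meeting $\overline Q_{k+1}$ is contained in $Q_k$. So $\bigcap Q_k$ is saturated by both foliations, and therefore empty.

The ideal arc of $Q_{k+1}$ lies in the interior of that of $Q_k$, because the four ideal points of the leaves through $p_{k+1}$ are distinct. A leaf ending in the intersection of these arcs would meet every $Q_k$, hence lie in all of them. So this intersection contains no ideal point of a leaf, and by (P4) it is a point.

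For interlaced strings $p_k'\in Q_k\cap Q_k'$, so the ends agree. Suppose now that the flags are on a common stable segment. The stable sides of $C_0$ and $C_0'$ share a subray, and make their perfect fits on the same side. Thus $W^u(p_1)=W^u(p_1')$. In the same way $W^s(p_2)=W^s(p_2')$, and so on. These common leaves converge to both ends. The unstable case is symmetric.
\end{proof}

\begin{lemma}\label{limits}
Let $y=(p,Q)$, where neither leaf through $p$ is periodic.
\begin{enumerate}
\item[(a)] If every stable leaf crossing the unstable side of $Q$ meets every unstable leaf crossing the stable side, then $Q$ contains a lozenge with corner $p$.
\item[(b)] If $y_n\to y$ and each $y_n$ starts a string of length $m$, then so does $y$, and the corners converge. If these strings are infinite then $\xi(y_n)\to\xi(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $u_a$ and $s_b$, for $a,b\in(0,\infty)$, be the leaves crossing the two sides, ordered away from $p$. Their intersections fill an open set $\Omega$. Let $I$ be the set of $b$ for which $u_a\cap s_b$ converges in $\oo$ as $a\to\infty$. Since there is no product region, $I$ is dense.

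So the $u_a$ accumulate in $\oo$. By (P4) their limit contains a leaf $u$ ending at the ideal point of the stable side of $Q$. This leaf is joined to $W^s(p)$ by perfect fits, so it is not periodic, and it is therefore the whole limit. Thus $I=\{b: s_b\cap u\ne\emptyset\}$ is an interval. Hence $I=(0,\infty)$, and $u$ makes a perfect fit with the stable side.

Likewise the $s_b$ converge to a single leaf $s$, which makes a perfect fit with the unstable side. If $u\cap s_b$ escapes as $b\to\infty$, then $\Omega$ is a $(3,1)$ ideal quadrilateral, which is impossible. So it converges to a point of $u\cap s$, and $\Omega$ is a lozenge.

(b) Two leaves crossing the sides of $Q$ cross the sides of the quadrant of $y_n$ for large $n$, and so they meet. By (a) there is a lozenge $C(y)$, and each of its points lies in $C(y_n)$ for large $n$.

Let $p_1$ be its other corner. Take a small rectangle around $p_1$ with one corner in $C(y)$, and let $u',s'$ be the leaves through the opposite corner. Only countably many leaves end at a given ideal point. So we can arrange that the closure of $u'$ misses that of $W^s(p)$, and the closure of $s'$ misses that of $W^u(p)$. By (P4), the closures of the leaves through the base point of $y_n$ converge to the closures of these two non periodic leaves. Hence for large $n$ neither $u'$ nor $s'$ meets $C(y_n)$. This forces the second corner of $C(y_n)$ into the small rectangle.

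The leaves through $p_1$ are again not periodic, so we can iterate. For each $k$ the ideal arc of the $k$-th quadrant converges as well, which gives convergence of the ends.
\end{proof}

A {\em family} is an equivalence class of leaves for the relation generated by perfect fits. Let $\ff^+(p)$ be the family of $W^s(p)$, and $\ff^-(p)$ that of $W^u(p)$. We call $p$ {\em tame} if these two families are finite and distinct. By (P4), distinct families have disjoint sets of ideal points.

A point of $M$ or $\oo$ is {\em recurrent} if its flags are both forward and backward recurrent in $\widehat M$. For $p=\Theta(z)$, forward recurrence gives a {\em forward return}: a sequence $g_n\in G$ with $g_n\phi_{t_n}z\to z$, where $t_n\to+\infty$, and $g_ny\to y$ for the flags $y$ at $p$. Backward returns are defined in the same way. A recurrent point which is not periodic lies on no periodic leaf.

\begin{lemma}\label{dich}
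A periodic point with finite tree is tame. If $p$ is recurrent and not periodic, then either $p$ is tame or some flag at $p$ starts an infinite string.
\end{lemma}

\begin{proof}
In the periodic case, (P1) shows that $\ff^+(p)$ consists of the stable leaves of the vertices at even distance from $p$ and the unstable leaves of those at odd distance. The remaining leaves through vertices form $\ff^-(p)$. So $p$ is tame if the tree is finite.

Let $p$ be recurrent and not periodic, with a forward return $g_n$. Suppose that the stable side of a quadrant $Q$ makes a perfect fit on the side of $Q$. Then a stable leaf crossing the unstable side close enough to $p$ meets every unstable leaf crossing the stable side.

Let $s$ and $u$ be arbitrary leaves crossing the two sides of $Q$. For large $n$ they cross the sides of $g_nQ$, so $g_n^{-1}s$ and $g_n^{-1}u$ cross the sides of $Q$. By (P2) the first crossing tends to $p$. Hence $g_n^{-1}s$ meets $g_n^{-1}u$, and so $s$ meets $u$. By Lemma \ref{limits}(a), the perfect fit belongs to a lozenge with corner $p$. A backward return deals with the perfect fits of $W^u(p)$.

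Let $C$ be a lozenge with corners $p$ and $p_1$. By Lemma \ref{limits}(b), $g_n$ is also a return for $p_1$ after passing to a subsequence. Let $u$ be an unstable leaf meeting $C$. By (P2), $g_nu$ accumulates on $p$, so it converges to $W^u(p)$ and to no other leaf. If $g_n$ were a forward return for $p_1$, then $g_nu$ would also accumulate on $p_1$. So it is a backward return. Symmetrically $p_1$ has a forward return, and hence is recurrent.

By induction, all corners reachable from $p$ through lozenges are recurrent and lie on non periodic leaves, and every perfect fit of their leaves belongs to one of these lozenges. None of these corners is obstructed, so the lozenges form a single string, which may be finite or infinite in either direction. If it is infinite in some direction we are done. If it is finite, the parity description above applies and $p$ is tame.
\end{proof}

\section{Metric properties: efficient points}

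\begin{define}
A point of $M$ is {\em efficient} if it has a neighborhood $V$ with the following property. There is $C$ such that every orbit segment $\phi_{[0,T]}(z)$ spends time at most $C(d(z,\phi_Tz)+1)$ over $V$.
\end{define}

The efficient points form an open invariant set, so we can also speak of efficient points of $\oo$. This section makes no assumption on free homotopy classes.

For a finite family $\ff$, let $\partial\ff\subset S$ be its finite set of ideal points, and let $|\ff|$ be the union of the closures of its leaves. Consider a limit $L$ of nonsingular leaves as in (P4). It follows from (P4) that
\begin{equation}\label{sat}
\text{if $L$ meets $\partial\ff$, or contains a line of a leaf of $\ff$, then } L\subset|\ff| .
\end{equation}

\begin{lemma}\label{attract}
Let $\ff$ be a finite family, and let $h_n\to\infty$ in $G$. Assume one of the following:
\begin{enumerate}
\item[(i)] for some arc $I\subset S$, the arcs $h_nI$ converge to a point of $\partial\ff$;
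\item[(ii)] $h_n\phi_{t_n}z_n\to w$, where $z_n$ is bounded, $t_n\to+\infty$ and $W^u(\Theta w)\in\ff$;
\item[(iii)] the same as (ii), with $t_n\to-\infty$ and $W^s(\Theta w)\in\ff$.
\end{enumerate}
Then after passing to a subsequence, $h_n\zeta$ accumulates only in $\partial\ff$ for a dense set of $\zeta\in S$.
\end{lemma}

\begin{proof}
First, no rectangle is taken into a fixed rectangle $K'$ by infinitely many elements $h$. Otherwise, choose a point $z$ over its interior and times $t$ such that the points $h\phi_tz$ are bounded. Then $|t|\to\infty$. By (P2) applied to $K'$, the elements $h^{-1}$ shrink the stable or the unstable segment of $K'$ through $h\Theta(z)$ to a point. This is absurd, since the image contains a fixed segment.

Take a locally finite cover of $\oo$ by rectangles $K_i$. Pass to a subsequence such that each $K_i\cap h_n^{-1}K_j$ is eventually empty or converges. If two points belong to $K_i\cap h_n^{-1}K_j$, so does the rectangle they span in $K_i$. By the previous paragraph, any two points of the limit lie on a common leaf segment of $K_i$. Hence the limit lies in a single leaf.

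Let $E$ be the countable set of these leaves together with all singular leaves. If $\ell,m\notin E$ meet at a point $p$, then $h_np$ leaves every compact subset of $\oo$.

Call a leaf $\ell\notin E$ {\em attracted} if $h_n\overline\ell$ accumulates only in $|\ff|$. Suppose that $\ell$ is attracted and that $m\notin E$ meets $\ell$ at $p$. Then $h_np$ accumulates only in $\partial\ff$, so $m$ is attracted by \eqref{sat}. Any two leaves outside $E$ are joined by a finite sequence of leaves outside $E$ in which consecutive ones meet. So if one of them is attracted, all are. Their ideal points are dense by (P4).

It remains to find one attracted leaf. In case (i), take a leaf outside $E$ with an ideal point in $I$. In case (ii), we may assume that all $\Theta(z_n)$ lie in one rectangle. Take an unstable leaf $u\notin E$ crossing it. By (P2) the leaves $h_nu$ contain points converging to $\Theta(w)$, so $u$ is attracted by \eqref{sat}. Case (iii) is symmetric.
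\end{proof}

\begin{proposition}\label{tame}
Tame points are efficient.
\end{proposition}

\begin{proof}
Let $p=\Theta(x)$ be tame, and write $\ff^\pm=\ff^\pm(p)$. Identify $S$ with a circle of length one, and let $|\cdot|$ denote Lebesgue measure. Fix a compact set $D\subset\mi$ whose translates cover $\mi$, and a finite symmetric generating set $X$ of $G$ containing $1$.

For $\delta>0$, let $U^\pm$ be the open $\delta$-neighborhood of $\partial\ff^\pm$, and let $V$ be the $\delta$-ball about $x$. Say that $h\in G$ is {\em ahead} if $|h^{-1}U^+|\ge1/2$, and {\em behind} if $|h^{-1}U^-|\ge 1/2$.

\medskip\noindent{\bf Step 1} $-$ For small $\delta$ the following hold.
\begin{enumerate}
\item[(a)] If $h$ is ahead and $s\in X$, then $hs$ is not behind.
\item[(b)] If the forward orbit of a point of $hD$ meets $V$, then $h$ is not ahead. If its backward orbit meets $V$, then $h$ is not behind.
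\end{enumerate}

Suppose that $h_n$ is ahead for $\delta_n\to0$. The number of components of $U^+$ is bounded. So after passing to a subsequence there is a fixed arc $I$ such that $h_nI$ converges to a point of $\partial\ff^+$. In particular $h_n\to\infty$.

If $h_ns$ is behind, there is likewise an arc $J$ such that $h_n(sJ)$ converges to a point of $\partial\ff^-$. If instead the first part of (b) fails, then $h_n\phi_{t_n}z_n\to x$ with $z_n\in D$ and $t_n\to+\infty$. In either case Lemma \ref{attract} gives a point of $I$ whose images accumulate only in $\partial\ff^-$, a contradiction. The second part of (b) is symmetric. Fix such a $\delta$.

\medskip\noindent{\bf Step 2} $-$ After shrinking $V$, and keeping $U^\pm$, there is $t_0$ with the following property. If $z\in V$, $k\in G$, $\phi_tz\in kV$ and $t\ge t_0$, then $U^+\cup kU^-=S$.

Otherwise there are $z_n\to x$, $t_n\to+\infty$ and $h_n=k_n^{-1}$ with $h_n\phi_{t_n}z_n\to x$, and points $\zeta_n\notin U^+$ with $h_n\zeta_n\notin U^-$. Pass to a subsequence with $\zeta_n\to\zeta$ and $h_n\zeta_n\to\zeta'$. By Lemma \ref{attract} we may assume that $h_n$ attracts a dense set to $\partial\ff^-$, and that $h_n^{-1}$ attracts a dense set to $\partial\ff^+$.

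Choose a closed arc $I$ around $\zeta$, disjoint from $\partial\ff^+$, with endpoints in the first dense set. Choose a closed arc $J$ around $\zeta'$ disjoint from $\partial\ff^-$. For large $n$ the arc $h_nI$ meets $J$ and has its endpoints outside $J$. So $h_n^{-1}J\subset I$. This is impossible, since $J$ meets the second dense set.

\medskip\noindent{\bf Step 3} $-$ Suppose that an orbit segment from $h_0D$ to $h_1D$ visits $k_1V,\dots,k_mV$ in this order, at times at least $t_0$ apart. Let
$$A_j=\{h\in G:\ k_j^{-1}h\text{ is ahead}\}.$$
By Step 2 we have $k_jU^+\cup k_{j+1}U^-=S$. So if $k_{j+1}^{-1}h$ is not behind, then $h\in A_j$. With (a) this gives $A_{j+1}X\subset A_j$. With (b) it gives $h_1\in A_{m-1}$ when $m\geq2$, while $h_0\notin A_1$.

Hence the word distance from $h_0$ to $h_1$ is at least $m-1$. A segment spending time $\tau$ over $V$ has such visits with $m\ge\tau/t_0$. This proves the proposition.
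\end{proof}

\begin{proposition}\label{birk}
Every point in a lozenge of a toral chain is efficient.

Moreover, let $\Pi_0\subset\mi$ be a properly embedded plane on which a group $A\cong\ZZ^2$ acts cocompactly. If an orbit goes arbitrarily far from $\Pi_0$ on both sides, then it lies in a lozenge of every toral chain of $A$.
\end{proposition}

\begin{proof}
Pass to a finite index subgroup of $A$ acting on the chain by translations. Choose the strips of (P6) equivariantly. Their union $\Pi$ is a properly embedded $A$-cocompact plane, and it separates $\mi$. An orbit over a lozenge of the chain crosses $\Pi$ exactly once. The corner orbits lie in $\Pi$, and all other orbits miss it.

Let $V$ be a small flow box centered at an interior point of a strip. Each complete passage of an orbit segment through a translate $kV$ crosses $k\Pi$. Different passages give different planes, and each of these planes separates the endpoints of the segment. Only boundedly many translates of $\Pi$ meet any unit ball. So the number of passages is at most linear in the distance between the endpoints. This proves the first statement.

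The tori $\Pi/A$ and $\Pi_0/A$ both carry the fundamental group of $\mi/A$, so they are homologous. Hence the two sides of $\Pi$ agree with those of $\Pi_0$ outside a bounded neighborhood of $\Pi_0$. An orbit as in the second statement therefore meets both sides of $\Pi$, and so crosses one of the strips.
\end{proof}

\section{Recurrent orbits and free homotopies}

\begin{lemma}\label{nearclosed}
Let $y_n$ be flags whose base points converge to a periodic point $c$ and lie on neither leaf through $c$. Then two of the $G$-translates of the $y_n$ are linked.
\end{lemma}

\begin{proof}
Pass to a subsequence of parallel flags in the interior of a rectangle $[0,1]^2$ with $c=(0,0)$. Suppose that they point in direction $(+,+)$ or $(-,-)$. For $m\gg n$, both coordinates of $y_m$ are smaller than those of $y_n$, so $y_m$ and $y_n$ are linked. Otherwise $y_n$ and $g_cy_n$ are linked for large $n$, because $g_c$ increases one coordinate and decreases the other.
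\end{proof}

The next proposition closes up an infinite string all at once. The usual closing argument would only reproduce a finite part of it.

\begin{proposition}\label{close}
Let $y_0$ be a flag at a recurrent, non periodic point, and suppose that it starts an infinite string. Then there are a flag $y$ in the closure of $Gy_0$ starting an infinite string, and a periodic point $r\in C(y)$, such that a nonzero power of $g_r$ fixes $\xi(y)$.
\end{proposition}

\begin{proof}
{\bf Case 1} $-$ Two translates $y,y'$ of $y_0$ are linked, with the base point $p'$ of $y'$ in $C(y)$.

Let $g_n$ be a forward return for $y'$. For large $n$ the flag $g_ny'$ is also linked with $y$. By Lemma \ref{ends},
$$g_n\xi(y')=\xi(g_ny')=\xi(y)=\xi(y').$$
By (P2), $g_n$ fixes a point $r$ near $p'$ together with its quadrants. Then $r\in C(y)$, as required.

\medskip\noindent{\bf Case 2} $-$ No two translates of $y_0$ are linked.

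By Lemma \ref{nearclosed}, the closure $X_0\subset M$ of the orbit contains no closed orbit. So it avoids the singular orbits and all periodic leaves. Let $Y$ be the closure of $Gy_0$ in the space of flags. No two flags in $Y$ are linked. By Lemma \ref{limits} they all start infinite strings, and $\xi$ is continuous on $Y$.

Call two parallel flags of $Y$ {\em neighbors} if the closed rectangle spanned by their base points, which may be degenerate, carries no other flag of $Y$ parallel to them.

\medskip\noindent\underline{Claim} $-$ Neighbors close enough to $y_0$ lie on a common leaf segment.

Otherwise there are neighbors tending to $y_0$ and spanning non degenerate rectangles $B_n$. Choose a bounded sequence $x_n\in\mi$ lying over one of the two neighbors. To each $z\in\mi$ over $X_0$ assign, continuously and equivariantly, a small disk $D(z)\subset\oo$ around $\Theta(z)$ lying in the interior of a rectangle. For instance, use the projection of a small transverse disk at $z$.

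By (P2), $B_n$ cannot stay in $D(\phi_tx_n)$ for all $t\ge0$. Let $t_n$ be the first time it touches the boundary. Then $t_n\to\infty$. Choose $h_n$ so that, after passing to a subsequence, $h_n\phi_{t_n}x_n$ converges. By (P2) the stable sides of $h_nB_n$ shrink. So we may assume that $h_nB_n$ converges to a non degenerate unstable segment.

Use coordinates in which the flags point in direction $(+,+)$ and this segment lies in $\{a=0\}$. Since the neighbors are not linked, their images have base points
$$(a_n,b_n)\to(0,b),\qquad (a_n',b_n')\to(0,b'),\qquad a_n<a_n',\quad b>b'.$$
The limit flags belong to $Y$. The flags at $(a_n,b_n)$ and $(0,b')$ are not linked, so $a_n\le0$. Likewise $a_n'\ge0$. One of these inequalities is strict, say $a_n<0$, the other case being symmetric. The flags at $(a_n,b_n)$ and $(0,b)$ are not linked, so $b_n\ge b$. But then $(0,b)$ lies in $h_nB_n$ and is neither of the two neighbors. This contradiction proves the claim.

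\medskip
Take a small rectangle $K$ around the base point of $y_0$, with coordinates in which $y_0$ points in direction $(+,+)$, and such that the claim applies on a neighborhood of $K$. Let $Z\subset K$ be the compact set of base points of the flags of $Y$ parallel to $y_0$. There are no linked pairs, so the function $a-b$ embeds $Z$ in $\mathbb R$, and consecutive points of $Z$ are neighbors.

By the claim and Lemma \ref{ends}, $\xi$ takes the same value at consecutive points. It therefore extends continuously over the gaps, as a constant on each gap, and has connected image. This image contains no ideal point of a leaf. So $\xi$ is constant on $Z$.

By recurrence there are three translates $y_1,y_2,y_3$ of $y_0$ with base points $(a_i,b_i)\in Z$ interior to $K$. No two are on a common leaf, since the leaves are not periodic. So we can number them with $a_1<a_2<a_3$ and $b_1>b_2>b_3$.

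Composing a forward return of $y_1$ with the element taking $y_1$ to $y_3$, we get $g_ny_1\to y_3$ with times tending to $+\infty$. For large $n$ the base point of $g_ny_1$ is in $Z$, so $g_n$ fixes the constant value of $\xi$. By (P2), $g_n$ fixes a point $r$ near $(a_3,b_1)$ together with its quadrants. This point lies in $C(y_2)$. Take $y=y_2$.
\end{proof}

\begin{lemma}\label{ray}
Let $y=(p,Q)$ and $r$ be as in Proposition \ref{close}. Then the tree of $r$ contains a ray from $r$ interlaced with the string of $y$. If the free homotopy class of $r$ is finite, then $p$ lies in a lozenge of a toral chain.
\end{lemma}

\begin{proof}
Let $Q'$ be the quadrant at $r$ containing $p_1$. It contains the quadrant $Q_1$ of the string. Since $\xi(y)$ is not an ideal point of a leaf, it lies in the interior of the ideal arc of $Q'$. By (P5), infinitely many vertices of the tree of $r$ lie in $Q'$. So the tree contains a ray whose first lozenge is in $Q'$. By Lemma \ref{inter} this ray is interlaced with the string, and all of its vertices have valence at most two.

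If the class is finite, the element $h$ of Lemma \ref{ztwo} shifts a tail of the ray into itself. The translates of this tail form a line whose vertices all have valence two. This line is therefore the whole tree, and it is a toral chain. In particular there is a second lozenge at $r$. By Lemma \ref{inter} it contains $p$.
\end{proof}

\begin{theorem}\label{recurrent}
If all free homotopy classes are finite, then every recurrent point which is not periodic is efficient.
\end{theorem}

\begin{proof}
If the point is tame, apply Proposition \ref{tame}. Otherwise, by Lemma \ref{dich}, one of its flags starts an infinite string. By Proposition \ref{close}, Lemma \ref{ray} and Proposition \ref{birk}, the closure of its orbit contains an efficient point. The efficient set is open and invariant, so it contains the given point.
\end{proof}

\section{Spiraling along tori}

In this section a {\em plane} is a lift $T\subset\mi$ of a JSJ torus, and a {\em piece} is a lift $P$ of a JSJ piece. Their stabilizers are $A_T\cong\ZZ^2$ and $H_P$. The pieces and planes are the vertices and edges of the JSJ tree. For a Seifert piece, $H_P=\pi_1(\Sigma)\times\langle f_P\rangle$, where $f_P$ is the fiber. A direction in $V_T=A_T\otimes\mathbb R$ is {\em special} if it is periodic or is the fiber direction of a Seifert piece adjacent to $T$.

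\begin{lemma}\label{closedorbits}
Suppose that all free homotopy classes are finite. If a periodic point $p$ is not efficient, then a nonzero power of $g_p$ lies in some $A_T$. Consequently only finitely many closed orbits are not efficient, and there are none if $M$ is hyperbolic.
\end{lemma}

\begin{proof}
By Proposition \ref{tame} and Lemma \ref{dich}, the tree of $p$ is infinite. By Lemma \ref{ztwo}, $g_p$ lies in a $\ZZ^2$ subgroup. So a power $g$ of $g_p$ lies in some $A_T$, or in the group of a Seifert piece $P$.

In the second case, suppose that $g$ lies in no boundary subgroup. Then its image in $\pi_1(\Sigma)$ has an axis in the interior of $\widetilde\Sigma$. Choose $\delta\in\pi_1(\Sigma)$ whose axis crosses this one. Let $\Pi_0\subset P$ be the vertical plane over the axis of $\delta$, which is cocompact under $\langle\delta,f_P\rangle$. The orbit $p$ is $g$-invariant, so it goes arbitrarily far from $\Pi_0$ on both sides. By Proposition \ref{birk} it is efficient, a contradiction.

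The finiteness follows because each JSJ torus has at most two periodic directions, and each gives one finite class.
\end{proof}

\begin{lemma}\label{ivt}
Let $u,v$ be orientation preserving homeomorphisms of $S$ whose fixed points accumulate on a point $\xi$ from the same side. Then one of the four maps $u^{\pm1}v^{\pm1}$ has infinitely many fixed points.
\end{lemma}

\begin{proof}
Identify $S-\{\xi\}$ with $\mathbb R$, so that there are fixed points $a_i\to+\infty$ of $v$ and $b_i\to+\infty$ of $u$. Replace $u$ and $v$ by their inverses if necessary, and pass to subsequences, so that $u(a_i)\ge a_i$ and $v^{-1}(b_i)\ge b_i$. Then $uv(a_i)\ge a_i$. Also $(uv)^{-1}(b_i)\ge b_i$, so $uv(b_i)\le b_i$. Now apply the intermediate value theorem.
\end{proof}

\begin{proposition}\label{three}
If a plane has free Seifert pieces on both sides, then there is an infinite free homotopy class. Every other plane has at most two special directions.
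\end{proposition}

\begin{proof}
Let $P$ be a free piece, and let $E$ be the fixed set of $f_P$ in $S$. It is non empty by Brouwer's theorem, so all nonzero powers of $f_P$ have the same fixed set. It is invariant under $H_P$.

Suppose that $E$ is the set of corners of a scalloped region $U$. The corners determine $U$: it is the set of points both of whose leaves separate two corners from the other two. So a finite index subgroup of $H_P$ preserves $U$. This is impossible, because $H_P$ is not virtually abelian.

By (P5), $E$ therefore has one or two points. By (P6), a plane in $\partial P$ has only one periodic direction. The second statement follows, since the fiber of a periodic piece spans a periodic direction.

Now let $T$ lie between free pieces $P$ and $P'$. The two fibers commute, so a power of each fixes the fixed set of the other. Hence they have the same fixed set $E$. Let $H<H_P$ and $H'<H_{P'}$ be the finite index subgroups fixing $E$ pointwise.

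Choose $\alpha\in A_T\cap H\cap H'$ which is a nonzero power of some $g_p$. It has at least four fixed points in $S$, so it fixes a point in a component $J$ of $S-E$. Since $f_P$ commutes with $\alpha$ and acts freely on $J$, the fixed points of $\alpha$ accumulate at both ends of $J$.

Take $k\in H-A_T$ and $k'\in H'-A_T$, and put $u=k\alpha k^{-1}$ and $v=k'\alpha k'^{-1}$. Their fixed points also accumulate at both ends of $J$. Since $\alpha$ is not a power of either fiber, $u\in H_P-A_T$ and $v\in H_{P'}-A_T$. So each product $u^{\pm1}v^{\pm1}$ acts as a translation on the JSJ tree, and none of its nonzero powers lies in a $\ZZ^2$ subgroup. Lemmas \ref{ivt} and \ref{ztwo} give an infinite class.
\end{proof}

The next lemma is a statement about the group $G$. Triangulate $M$ with the JSJ tori as subcomplexes, and lift the triangulation to $\mi$. Give the tori flat structures, so that each plane $T$ is an affine plane over $V_T$, with $G$-invariant norms.

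A {\em jump} is an ordered pair of vertices in one plane $T$, and it has a vector in $V_T$. Call the jump {\em periodic} if its vector lies in $A_T$ and spans a periodic direction. Such a jump has the {\em label} $P$ if it is parallel to the fiber of a Seifert piece $P$ adjacent to $T$. Otherwise its label is the pair consisting of $T$ and its direction. For each label choose a generator of the corresponding cyclic group, so that a jump with this label has an integer exponent.

\begin{lemma}\label{nocancel}
Suppose that every plane has at most two special directions. There is $C$ with the following property. Let $\lambda$ be a closed path consisting of $N$ edges and any number of periodic jumps, and let $m(a)$ be the sum of the exponents of its jumps with label $a$. Then
$$\sum_a|m(a)|\ \le\ CN .$$
\end{lemma}

\begin{proof}
We start with an estimate for a group hyperbolic relative to finitely many abelian subgroups. Consider a trivial word of length $n$ in a finite generating set and the elements of these subgroups. It traces a closed path. For each peripheral coset, add up the peripheral letters of the path which lie in that coset. Then {\em the norms of these totals have sum $O(n)$.}

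Indeed, the relative Dehn function is linear \cite{Os}. So in the free product of the free group on the generators with the peripheral subgroups, the word is a product of $O(n)$ conjugates of finitely many relators. The totals are unchanged by reduction in the free product. For words that are trivial in the group they are additive under products, and they are permuted by conjugation. This proves the estimate.

Regard the edges of $\lambda$ contained in planes as additional jumps of bounded size. Every other edge lies in a unique piece. Let $N_P$ be the number of these edges in $P$.

Let $T$ be the plane between $P$ and $P'$, and let $u(T)\in V_T$ be the sum of the vectors of all jumps in $T$. Let $e_P(T)\in V_T$ be the sum of the displacements of the excursions of $\lambda$ which leave $T$ on the side of $P$ and return to $T$. Since $\lambda$ is closed,
\begin{equation}\label{balance}
u(T)+e_P(T)+e_{P'}(T)=0 .
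\end{equation}

If $N_P=0$, then all the $e_P(T)$ vanish. Otherwise keep the $N_P$ edges in $P$, and replace each maximal remaining subpath by one jump in a boundary plane of $P$. This gives a closed path $\lambda_P$ in $P$ with at most $2N_P$ steps. By \eqref{balance}, its jumps in $T$ add up to $-e_P(T)$.

If $P$ is hyperbolic, the estimate applies to $H_P$ relative to its cusp subgroups. It gives $\sum_T\|e_P(T)\|=O(N_P)$.

If $P=\widetilde\Sigma\times\mathbb R$ is Seifert, write $e_P(T)=t_P(T)f_P+\epsilon_P(T)$, where $\epsilon_P(T)$ is parallel to $\partial\Sigma$. Apply the estimate to the projection of $\lambda_P$ to $\widetilde\Sigma$, using $\pi_1(\Sigma)$ relative to its boundary subgroups. Also use that the total change of height along $\lambda_P$ is zero. This gives
\begin{equation}\label{seifert}
\sum_T\|\epsilon_P(T)\|=O(N_P),\qquad \Bigl|\sum_Tt_P(T)\Bigr|=O(N_P).
\end{equation}

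Thus the sum of the vectors of the periodic jumps in $T$ equals
$$-\,t_P(T)f_P-t_{P'}(T)f_{P'}+\rho(T),\qquad\text{where}\quad\sum_T\|\rho(T)\|=O(N).$$
Here the term belonging to a hyperbolic piece is omitted.

By hypothesis, $V_T$ has a basis containing a generator of each special direction, and we can choose these bases from finitely many $G$-orbits. Compare coefficients. If $a$ is a label in $T$ which is not a fiber, then $|m(a)|=O(\|\rho(T)\|)$. For the label $P$, add the coefficients of $f_P$ over all $T\subset\partial P$. By \eqref{seifert},
$$|m(P)|=O\Bigl(N_P+\sum_{T\subset\partial P}\|\rho(T)\|\Bigr).$$
Summing over all labels proves the lemma.
\end{proof}

\begin{lemma}\label{once}
Let $\Gamma$ be a finite set of closed orbits. There is $\epsilon>0$ such that no orbit of $\phi_t$ comes within $\epsilon$ of two distinct lifts of orbits of $\Gamma$ which are vertices of the same tree.
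\end{lemma}

\begin{proof}
Suppose not. After translating by $G$ and passing to a subsequence, there are points $z_n$ converging to a point of a lift $c$, and times $t_n\ge0$, such that $\phi_{t_n}z_n$ is arbitrarily close to another vertex $c_n$ of the tree of $c$. The lifts form a locally finite collection, so $t_n\to\infty$. We may assume that $h_nc_n=c'$ is fixed and that $h_n\phi_{t_n}z_n$ converges to a point of $c'$.

We may also assume that the points $h_n\Theta(z_n)$ lie in one rectangle with corner $c'$. The unstable segment $J_n$ of this rectangle through $h_n\Theta(z_n)$ meets $W^s(c')$. By (P2), $h_n^{-1}J_n\to c$. So $W^s(c_n)$ passes arbitrarily close to $c$, and therefore meets $W^u(c)$. This contradicts (P1).
\end{proof}

\begin{theorem}\label{spiral}
Suppose that every plane has at most two special directions. Let $\Gamma$ be a finite set of closed orbits, each with a multiple homotopic into a JSJ torus. Consider orbit segments of durations $T_n\to\infty$ whose time averages converge to a measure supported on $\Gamma$. Then the distance $d_n$ between their endpoints in $\mi$ is not $o(T_n)$.
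\end{theorem}

\begin{proof}
Choose thin tubular neighborhoods $V'$ and $V$ of $\Gamma$, with $\overline{V'}\subset V$ and with $V$ inside the $\epsilon$-neighborhood given by Lemma \ref{once}. A {\em passage} is a maximal subsegment which stays over $V$ and meets $V'$. The time spent outside $V'$ is $o(T_n)$, and a definite amount of it separates any two passages. So there are $o(T_n)$ passages, and they account for all but $o(T_n)$ of the time.

Each lift $c$ of an orbit of $\Gamma$ stays at bounded distance from a line in a periodic direction of some plane. The bound is uniform, since $\Gamma$ is finite. If $V$ is thin enough, a passage of duration $\tau$ follows one such $c$ in the flow direction, for a distance comparable to $\tau$ up to an additive constant. So its endpoints are at bounded distance from those of a periodic jump. The exponent of this jump has absolute value at least $\kappa\tau-C$, for constants $\kappa>0$ and $C$, and its sign is determined by $c$.

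Replace the passages by these jumps, and the rest of the segment by edge paths. Close up with a shortest edge path. If $d_n=o(T_n)$, the resulting closed path has $N=o(T_n)$ edges.

Two jumps with the same label follow lifts with commensurable stabilizers. These lifts are vertices of the same tree, so by Lemma \ref{once} they are equal. Hence the exponents of the two jumps have the same sign. It follows that
$$\sum_a|m(a)|\ \ge\ \kappa T_n-o(T_n).$$
This contradicts Lemma \ref{nocancel}.
\end{proof}

\section{Quasigeodesic pseudo-Anosov flows}

\begin{proof}[Proof of the Main theorem]
Clearly (2) implies (1).

Assume (1), and suppose that a periodic point $p$ has an infinite class. By (P7), infinitely many closed orbits of this class lie in the closure of a single orbit, and their periods tend to infinity. The quasigeodesic inequality for that orbit passes to its closure with the same constant $C$.

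Lift one of these closed orbits to a vertex of the tree of $p$. Then $g_p$ acts on it as a shift by a time whose absolute value $\tau$ is at least the period. For $z$ on this lift, $n\tau\le C(d(z,g_p^nz)+1)$. Thus
$$\tau\ \le\ C\lim_{n\to\infty}\frac{d(z,g_p^nz)}{n}.$$
The right hand side does not depend on $z$, so the periods are bounded. This contradiction proves (3).

Assume (3), and suppose that (2) fails. There are orbit segments with durations $T_n$ and endpoint distances $d_n$ such that $T_n\ge n(d_n+1)$. Pass to a subsequence whose time averages converge to an invariant probability measure $\mu$ on $M$. Every efficient point has an open neighborhood of $\mu$-measure zero.

Apply Poincar\'e recurrence in $\widehat M$. It shows that $\mu$-almost every point not on a closed orbit is recurrent, and hence efficient by Theorem \ref{recurrent}. So $\mu$ is concentrated on the closed orbits which are not efficient.

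If $M$ is hyperbolic, this already contradicts Lemma \ref{closedorbits}. In the other case, that lemma shows that $\mu$ is supported on a finite set $\Gamma$ as in Theorem \ref{spiral}. By Proposition \ref{three}, every plane has at most two special directions. So Theorem \ref{spiral} contradicts $d_n=o(T_n)$.
\end{proof}

For Theorem A we need one more fact about infinite classes.

\begin{proposition}\label{path}
If a periodic point has an infinite free homotopy class, then its tree has no obstructed vertex. In particular the tree is a ray or a line.
\end{proposition}

\begin{proof}
Suppose that there is an obstructed vertex. The quotient of the tree by its stabilizer is infinite and locally finite, and it has finitely many obstructed vertices. So the tree contains a ray $r_0,r_1,\dots$ in which $r_0$ is the only obstructed vertex, and the $r_k$ project to distinct closed orbits for large $k$. Let $y_k$ be the flag at $r_k$ pointing to $r_{k-1}$. It starts a string of length $k$ ending at $r_0$.

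No two translates of the $y_k$ are linked. Otherwise Lemma \ref{inter} would put the last corner of one of the two strings inside a lozenge, although that corner is obstructed. By Lemma \ref{nearclosed}, the closed orbits $r_k$ accumulate on no closed orbit.

So the orbits of the $y_k$ accumulate in $\widehat M$ on a non empty compact invariant set which meets no periodic leaf. By Lemma \ref{limits}, its flags start infinite strings. Apply Proposition \ref{close} and Lemma \ref{ray} to a point of a minimal subset. We get a flag $y$ in this set and an infinite chain interlaced with the string of $y$.

A translate of some $y_k$ which is close enough to $y$ has its string interlaced with the same infinite chain. By Lemma \ref{inter}, a translate of $r_0$ then lies in a lozenge. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
If the flow is quasigeodesic, then (ii) holds by the Main theorem, and (i) holds by Proposition \ref{three}.

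Conversely, assume (i) and (ii), and suppose that $p$ has an infinite class. Its tree is a ray or a line by Proposition \ref{path}. If a nonzero power of $g_p$ lay in a $\ZZ^2$ subgroup, that subgroup would translate the tree and the class would be finite. So $g_p$ is not in the group of a Seifert piece. By (ii) it is not in the group of a hyperbolic piece. Hence it translates an axis in the JSJ tree.

Let $P$ be a piece on this axis, and let $T,T'$ be its two boundary planes on the axis. Every vertex of the tree of $p$ is a $g_p$-invariant orbit, so it goes arbitrarily far on both sides of $T$ and of $T'$. By Proposition \ref{birk}, it lies in a lozenge of every toral chain of $A_T$ and of $A_{T'}$. Distinct vertices lie in distinct lozenges, because their leaves are disjoint.

Suppose that $P$ is a periodic Seifert piece. Use the axes of $A_T$ and $A_{T'}$ in the tree of the fiber. The edges of that tree are disjoint lozenges, so the two axes share infinitely many edges, and hence a ray. Choose $h\in A_T$ and $h'\in A_{T'}$ shifting this ray by the same positive amount. Then $h^{-1}h'$ fixes a vertex, so it has a nonzero power in $\langle f_P\rangle$. Thus $h$ and $h'$ have the same non trivial image in $\pi_1(\Sigma)$. This is impossible for distinct boundary planes.

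Suppose that $P$ is hyperbolic. A ray in the tree of $p$ is an infinite string, with some end $\xi$. By Lemma \ref{inter} it is interlaced with a ray of a toral chain of $A_T$. That ray is then eventually a string, and has the same end $\xi$. By Lemma \ref{ends}, some non trivial $\alpha\in A_T$ has fixed points accumulating on $\xi$ from both sides. The same holds for some non trivial $\alpha'\in A_{T'}$.

In $H_P\subset PSL_2(\mathbb C)$ the elements $\alpha,\alpha'$ are parabolic with different fixed points. So for large $m$ all four products $\alpha^{\pm m}\alpha'^{\pm m}$ are loxodromic, and none of their nonzero powers lies in a $\ZZ^2$ subgroup. By Lemmas \ref{ivt} and \ref{ztwo}, one of them represents an infinite class. This contradicts (ii).

So every piece on the axis is a free Seifert piece, which contradicts (i). Therefore all classes are finite, and the Main theorem applies.
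\end{proof}

\section{Concluding remarks}

\noindent{\bf Hyperbolic pieces.} Theorem A leaves condition (ii) in dynamical form. We have not described the flows in a hyperbolic piece for which it fails. For Anosov flows in closed hyperbolic manifolds they are the $\mathbb R$-covered ones \cite{Fe5}.

\medskip\noindent{\bf Flows which are not quasigeodesic.} Section 4 applies to every pseudo-Anosov flow. It shows that orbit segments can be asymptotically inefficient only if they spend almost all of their time away from any given compact set of tame points, and cross any given Birkhoff torus a sublinear number of times.

\medskip\noindent{\bf Constants.} The proof is by compactness, and gives no explicit quasigeodesic constant. Estimating this constant, for example from a Markov partition and the gluing data of the JSJ decomposition, would require quantitative versions of Propositions \ref{tame} and \ref{close}.

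\end{document}
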